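\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Pf}{\operatorname{Pf}}

\begin{document}
\title{Good Reduction of Calabi--Yau Manifolds\\
Is Not Determined by Their Periods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Trivial monodromy does not force a degeneration of Calabi--Yau manifolds to
have a smooth limit. We show that no finer condition on the periods can
characterize the existence of such a limit. In every dimension $n\geq4$ we
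construct two families of simply connected Calabi--Yau manifolds over the
punctured disk with isomorphic variations of rational Hodge structure in all
degrees. The first extends smoothly over the disk. The second has no smooth
K\"ahler limit after any base change. In dimension five the isomorphism is
integral, the limit Hodge structure is generic, and the fibers are derived
equivalent. For every prime $p$ and every $n\geq4$ we also construct two
Calabi--Yau $n$-folds over a $p$-adic field with isomorphic Galois
representations, of which exactly one has potentially good reduction.
\end{abstract}
\tableofcontents

\section{Introduction}

\subsection{General Remarks}

A basic question about a family of projective manifolds over a punctured disk
is whether the missing fiber can be chosen smooth. Its arithmetic form asks
whether a variety over a $p$-adic field has good reduction. For several
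classes of varieties with trivial canonical bundle the answer can be read from
cohomology. For abelian varieties this is the criterion of N\'eron, Ogg and
Shafarevich \cite{SeT}. For K3 surfaces it follows from \cite{Kul} and
\cite{PP}, with arithmetic versions, under a semistable reduction hypothesis,
in \cite{LM} and \cite{CLL}. For hyperk\"ahler manifolds it holds up to
birational modification \cite{KLSV}. In each case a smooth limit exists after
base change exactly when the monodromy is finite.

For Calabi--Yau (CY) manifolds finite monodromy is not enough. This is shown by
degenerations with isolated hypersurface singularities \cite{Vo}, \cite{Wa},
by a family of threefolds of Cynk and van Straten \cite{CvS}, and by the
$p$-adic examples of Chmiel and Oczko \cite{CO}. These results concern the
monodromy alone. They leave open the problem of finding a finer criterion in
terms of the variation of Hodge structure or the Galois representation. Such a
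criterion is plausible, since in the complex examples just quoted the singular
fiber is visible in the limit Hodge structure, which fails to be simple (see
Section 7).

We solve this problem in the negative in every dimension $n\geq4$. We construct
two families of CY $n$-folds with the same variations of Hodge structure, one
with a smooth limit and one without (Theorem \ref{main}), and we do the same
for Galois representations (Theorem \ref{arith}). The family without a smooth
limit has trivial monodromy even as a family of symplectic manifolds. In
dimension five its limit Hodge structure is Hodge generic, and the example also
shows that the existence of a smooth limit is not a derived invariant (Theorem
\ref{five}). Smooth limits are required to be K\"ahler, or projective in the
arithmetic case, as they are in the positive results above. Our method does not
apply in dimension three.

The examples come from the Pfaffian--Grassmannian correspondence of R\o dland
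\cite{Ro}, Borisov--C\u ald\u araru \cite{BC} and Kuznetsov \cite{Kuz}. It
attaches two varieties to a linear system of alternating forms. We let the
system acquire one form with a five dimensional kernel. For the classical
threefolds this makes both varieties singular. With one more dimension
available, the Grassmannian variety stays smooth while the Pfaffian variety
becomes singular.

\subsection{Description of the Paper}

\textbf{Section 2} fixes the meaning of good reduction and collects standard
facts about Pfaffians.

\textbf{Section 3} recalls the Pfaffian--Grassmannian correspondence, in a
relative form.

\textbf{Section 4} compares the integral cohomology of its two sides.

\textbf{Section 5} gives a criterion which excludes smooth limits.

\textbf{Section 6} contains the construction of the families and the proofs of
the main theorems.

\textbf{Section 7} compares them with degenerations having complete
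intersection singularities, and lists what remains open.

\section{Basic Definitions and Notations}

\subsection{Smooth Fillings and Good Reduction}

A \emph{CY $n$-fold} is a smooth projective variety of dimension $n$ over a
field of characteristic zero which is geometrically connected and simply
connected, has trivial canonical bundle, and has $H^i(\OO)=0$ for $0<i<n$. We
write $\Delta$ for a disk, which we shrink when necessary, and
$\Delta^*=\Delta\setminus0$.

\begin{definition}
A family $(Y_t)_{t\in\Delta^*}$ has a \emph{smooth filling} if there are
$e\geq1$ and a proper holomorphic submersion $\YY'\to\Delta$ with K\"ahler
central fiber such that $Y'_s\cong Y_{s^e}$ for all small $s\neq0$.
\end{definition}

\begin{definition}
Let $R$ be a henselian discrete valuation ring with fraction field $K$. A
smooth projective variety $Y$ over $K$ has \emph{potentially good reduction}
if, after a finite extension of $K$, it is the generic fiber of a smooth proper
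algebraic space over $R$ whose special fiber is projective.
\end{definition}

\subsection{Alternating Forms}

Let $V$ be a vector space of odd dimension $N=2m+1\geq7$ over a field of any
characteristic. Let $G=\Gr(2,V)$. It has dimension $2N-4$ and canonical bundle
$\OO(-N)$. In the projective space $\PP(\wedge^2V^*)$ of alternating forms we
consider
\[
\Sigma=\{\alpha:\dim\ker\alpha\geq5\}\ \subset\
\Pf=\{\alpha:\dim\ker\alpha\geq3\}.
\]
The scheme $\Pf$ is defined by the Pfaffians of size $N-1$. We use three
standard facts.

\textbf{(P1)} For $\alpha\neq0$ the hyperplane section
$H_\alpha=\{U\in G:\alpha|_U=0\}$ has singular locus $\Gr(2,\ker\alpha)$.

\textbf{(P2)} Let $W=\ker\alpha$. The Schur complement is a smooth map $\sigma$
from a neighborhood of $\alpha$ to $\wedge^2W^*$. It vanishes at $\alpha$, and
its differential there is the restriction of forms to $W$. If $\dim W=3$, then
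$\Pf=\sigma^{-1}(0)$ near $\alpha$. If $\dim W=5$, then
$\Sigma=\sigma^{-1}(0)$, and $\Pf$ is the preimage of the cone over
$\Gr(2,5)\subset\PP^9$. The codimension of $\Sigma$ is $10$.

\textbf{(P3)} Let $\varphi$ be a morphism from a regular scheme $P$ to
$\PP(\wedge^2V^*)$. Every component of $\varphi^{-1}(\Pf)$ has codimension at
most $3$. If the codimension is $3$, then $\varphi^{-1}(\Pf)$ is Gorenstein,
and its dualizing sheaf is the restriction of $\omega_P\otimes\varphi^*\OO(N)$.
This holds over a discrete valuation ring as well. (See \cite{BE}.)

\section{Review of the Pfaffian--Grassmannian Correspondence}

Let $B$ be a smooth projective geometrically connected variety, and let
$\LL\subset\wedge^2V^*\otimes\OO_B$ be a subbundle of rank $r$. Let
$P=\PP(\LL)$ be the bundle of lines in $\LL$, let
$\varphi:P\to\PP(\wedge^2V^*)$ be the natural map, and let
$\xi=c_1(\varphi^*\OO(1))$. Put
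\begin{align*}
X&=\{(b,U)\in B\times G:\ \alpha|_U=0\text{ for all }\alpha\in\LL_b\},\\
Y&=\varphi^{-1}(\Pf)\subset P,\\
Q&=\{(b,\alpha,U)\in P\times G:\ \alpha|_U=0\}.
\end{align*}
Locally $X$ is given by $r$ equations. We call $X$ \emph{transverse} if it is
smooth of codimension $r$. The next lemma is the relative form of an argument
in \cite{BC}.

\begin{lemma}\label{dual}
If $X$ is transverse, then $Q$ is smooth, and $Y$ is smooth of codimension $3$
in $P$ outside $\varphi^{-1}(\Sigma)$.
\end{lemma}

\textbf{Proof of Lemma \ref{dual}:} Suppose that the equation of $Q$ has zero
differential at $(b,\alpha,U)\in Q$. The derivatives along the fiber of
$P\to B$ show that $(b,U)\in X$. Extend $\alpha$ to a member of a local frame of
$\LL$. It gives one of the $r$ local equations of $X$, and this equation has
zero differential at $(b,U)$. This contradicts transversality.

Now let $(b,\alpha)\in Y$, with $W=\ker\alpha$ of dimension $3$. By (P2) we
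have to show that the differential $T_{(b,\alpha)}P\to\wedge^2W^*$ is onto.
Otherwise its image kills a nonzero vector of $\wedge^2W$. This vector is
decomposable, so it defines a plane $U\subset W$. At $(b,\alpha,U)$ the
equation of $Q$ then has zero derivative along $P$, and by (P1) also along $G$.
We have just excluded this. Lemma \ref{dual} is proved. $\blacksquare$

\medskip
Assume that $r=N$, that $X$ is transverse, and that $Y$ has codimension $3$.
Then $X$ and $Y$ have dimension $\dim B+N-4$. By adjunction and (P3),
\begin{equation}\label{can}
\omega_X\text{ and }\omega_Y\text{ are the pullbacks of }
\omega_B\otimes(\det\LL)^{-1}.
\end{equation}

\section{Comparison of the Cohomology Groups}

In this section the ground field has characteristic zero. Cohomology means
either singular cohomology with coefficients in $\ZZ$, with its Hodge
structure, or geometric \'etale cohomology with coefficients in $\ZZ_\ell$,
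with its Galois action. The idea of comparing $X$ and $Y$ through the two
projections of $Q$ is taken from Borisov \cite{Bo}; see also \cite{BL} and
\cite{Lat}. We need a version which is integral and works in families.

\begin{theorem}\label{coh}
Suppose that $r=N$, that $X$ is transverse, and that
$\varphi^{-1}(\Sigma)=\emptyset$. Then for every $k$ there is an isomorphism
\[
H^k(X)\oplus C^k\cong H^k(Y)\oplus C^k,
\]
where $C^k$ is a direct sum of Tate twists of groups $H^j(B)$ with
$j\equiv k\pmod 2$. If $B$ and $\LL$ are fixed and the embedding of $\LL$
varies holomorphically, this is an isomorphism of variations of Hodge
structure, with $C^k$ constant.
\end{theorem}

The proof rests on two lemmas. We suppress Tate twists.

\begin{lemma}\label{LH}
Let $f:Q\to T$ be a surjective morphism of smooth projective geometrically
connected varieties, smooth over the complement of a smooth proper subvariety
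$Z\subset T$. Let $x_1,\dots,x_a,\eta$ be homogeneous classes of algebraic
cycles on $Q$. Suppose that the $x_i$ restrict to a basis of the cohomology of
each fiber over $T\setminus Z$, and that the $x_i$ and $\eta$ restrict to a
basis for each fiber over $Z$. Then
\[
H^*(Q)\cong\bigoplus_iH^*(T)\,x_i\ \oplus\ H^*(Z)\,\eta .
\]
\end{lemma}

\textbf{Proof of Lemma \ref{LH}:} The $x_i$ define a morphism
$\bigoplus_i\ZZ_T[-\deg x_i]\to Rf_*\ZZ$. By proper base change its cone has a
single cohomology sheaf. This sheaf is supported on $Z$, and $\eta$ is a basis
of each of its stalks there. So the cone is $\ZZ_Z[-\deg\eta]$, and we get a
long exact sequence
\[
\cdots\to\bigoplus_iH^*(T)\,x_i\overset{u}{\to}H^*(Q)
\overset{v}{\to}H^*(Z)\,\eta\to\cdots
\]
The map $v$ is the restriction to $f^{-1}(Z)$, followed by taking the
coefficient of $\eta$ in the Leray--Hirsch decomposition. Thus $u$ and $v$
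respect the Hodge structures and the Galois actions.

Define $w(z)=(f_*(zx_j))_j$. The map $wu$ is $H^*(T)$-linear with matrix
$(f_*(x_ix_j))$. Modulo the nilpotent ideal $H^{>0}(T)$ this is the
intersection matrix of a smooth fiber, which is invertible by Poincar\'e
duality. Hence $(wu)^{-1}w$ is a left inverse of $u$, and the sequence splits.
Lemma \ref{LH} is proved. $\blacksquare$

\begin{lemma}\label{hyp}
There are graded direct summands $I_{m-1}\subset I_m$ of $H^*(G)$ such that
restriction gives $H^*(H_\alpha)=H^*(G)/I_s$ whenever $\alpha$ has rank $2s$,
$s\in\{m-1,m\}$. The group $I_s$ has rank one in the degrees $4N-8-4i$ with
$0\leq i<s$, and is zero in all other degrees.
\end{lemma}

\textbf{Proof of Lemma \ref{hyp}:} We may work over $\CC$. The complement
$G\setminus H_\alpha$ is a bundle of affine spaces over the variety of
symplectic planes in $V/\ker\alpha$. This variety is
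$Sp_{2s}/(Sp_2\times Sp_{2s-2})$, and it retracts onto the quaternionic
projective space $\mathbb{HP}^{s-1}$. So
\[
H^*(G\setminus H_\alpha)=\ZZ[c_2]/(c_2^s)=H^*(G)/(c_1,c_2^s),
\]
where $c_1,c_2$ are the Chern classes of the tautological bundle. The map
$H^*_c(G\setminus H_\alpha)\to H^*(G)$ is the transpose of this surjection.
It is therefore split injective, and its image $I_s$ is the orthogonal
complement of the ideal $(c_1,c_2^s)$. The exact sequence of the pair
$(G,H_\alpha)$ gives the result. Lemma \ref{hyp} is proved. $\blacksquare$

\medskip
\textbf{Proof of Theorem \ref{coh}:} By Lemma \ref{dual}, $Q$ and $Y$ are
smooth. The fibers of $Q\to B\times G$ are $\PP^{N-2}$ outside $X$ and
$\PP^{N-1}$ over $X$. Lemma \ref{LH}, with the classes $1,\xi,\dots,\xi^{N-2}$
and $\eta=\xi^{N-1}$, gives
\begin{equation}\label{one}
H^*(Q)\cong\bigl(H^*(B)\otimes H^*(G)\otimes H^*(\PP^{N-2})\bigr)
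\oplus H^{*-2N+2}(X).
\end{equation}
The fibers of $Q\to P$ are the $H_\alpha$. The rank of $\alpha$ is $2m$ outside
$Y$, where the map is smooth by (P1), and $2m-2$ on $Y$. Let $J$ be a graded
complement of $I_m$ in $H^*(G)$. By Lemma \ref{hyp} we have
$I_m=I_{m-1}\oplus\ZZ\eta$ with $\deg\eta=2N-2$. Lemma \ref{LH} now gives
\begin{equation}\label{two}
H^*(Q)\cong\bigl(H^*(B)\otimes H^*(\PP^{N-1})\otimes J\bigr)
\oplus H^{*-2N+2}(Y).
\end{equation}
It remains to compare the first summands. Give $q$ degree $2$, and put
$[j]=1+q+\dots+q^{j-1}$ and $\theta=1+q^2+\dots+q^{2m-2}$. The Poincar\'e
polynomials of $G$ and $I_m$ are $[N]\theta$ and $q^{N-1}\theta$. So that of
$J$ is $[N-1]\theta$. In both (\ref{one}) and (\ref{two}) the first summand is
thus $H^*(B)$ tensored with a free graded module of Tate type with Poincar\'e
polynomial $[N][N-1]\theta$. All the maps used are defined in families.
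Theorem \ref{coh} is proved. $\blacksquare$

\section{A Criterion for the Absence of Smooth Limits}

The following criterion is a variant of the theorem of Matsusaka and Mumford
\cite{MM}, and we follow their argument.

\begin{theorem}\label{crit}
Let $R$ be the ring $\CC\{t\}$ of convergent power series or the ring of
integers of a $p$-adic field. Let $\YY$ be a flat projective $R$-scheme whose
generic fiber $Y$ is a CY $n$-fold, $n\geq3$. Suppose that:
\begin{enumerate}
\item the geometric special fiber $Y_0$ is normal, singular and not ruled;
\item every ample line bundle on the geometric generic fiber has a positive
power which comes from an ample line bundle on $\YY$.
\end{enumerate}
Then $Y$ does not have potentially good reduction.
\end{theorem}

\textbf{Proof of Theorem \ref{crit}:} The hypotheses are preserved by finite
extensions of $R$, which we make freely. The scheme $\YY$ is normal, and $Y_0$
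is connected, hence integral. Suppose that $\YY'$ is a smooth proper model of
$Y$ with projective special fiber $Y_0'$.

Since $H^2(Y,\OO)=0$, divisor classes span the second $\ell$-adic cohomology
of $Y$. Line bundles on $Y$ extend to the regular space $\YY'$. By smooth and
proper base change their classes span the second cohomology of $Y'_0$, and so
they span its N\'eron--Severi group over $\QQ$. Hence some line bundle $M'$ on
$\YY'$ is ample on $Y_0'$. Then $M'$ is ample and $\YY'$ is a projective
scheme. By condition 2, after taking a power, $M'$ agrees on $Y$ with an ample
line bundle $M$ on $\YY$.

The birational map $\YY\dashrightarrow\YY'$ is defined at the generic point of
$Y_0$. By Abhyankar's lemma, an exceptional divisor of a birational morphism
to a regular excellent scheme is ruled \cite[VI.1.2]{Ko}. So $Y_0$ is not
contracted, and the map is an isomorphism in codimension one. The special
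fibers are integral principal divisors, so $M$ and $M'$ correspond under this
map. By normality their section rings are isomorphic. Taking Proj we get
$\YY\cong\YY'$, although $Y_0$ is singular. Theorem \ref{crit} is proved.
$\blacksquare$

\begin{corollary}\label{fill}
If a flat projective family $\YY\to\Delta$ satisfies the hypotheses of Theorem
\ref{crit} over $\CC\{t\}$, then its restriction to $\Delta^*$ has no smooth
filling.
\end{corollary}

\textbf{Proof of Corollary \ref{fill}:} Let $\YY'\to\Delta$ be a smooth
filling. Hodge numbers are constant near a K\"ahler fiber, so
$H^2(Y_0',\OO)=0$. Hence $Y_0'$ is projective and its ample line bundles extend
to $\YY'$. Thus $\YY'$ is projective over a smaller disk, and it defines a
smooth projective scheme over $\CC\{s\}$. The isomorphisms $Y_s'\cong Y_{s^e}$
are parametrized by countably many spaces which are quasi-projective over the
disk. One of them must dominate the disk. So the generic fibers become
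isomorphic over a finite extension, contrary to Theorem \ref{crit}.
$\blacksquare$

\section{Construction of Families of CY Manifolds with the Same Periods}

\subsection{Statement of the Results}

\begin{theorem}\label{main}
For every $n\geq4$ there are smooth projective families $(X_t)$ and $(Y_t)$ of
CY $n$-folds over $\Delta^*$ such that:
\begin{enumerate}
\item the variations of Hodge structure $H^k(X_t,\QQ)$ and $H^k(Y_t,\QQ)$ are
isomorphic for every $k$;
\item $(X_t)$ extends to a smooth projective family over $\Delta$;
\item $(Y_t)$ has no smooth filling;
\item over a circle around $0$, the family $(Y_t)$ with its Fubini--Study form
is a trivial bundle of symplectic manifolds.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{five}
For $n=5$ the families can be chosen so that, in addition:
\begin{enumerate}
\item the isomorphisms are defined over $\ZZ$, and in degree $5$ the
isomorphism preserves the intersection form;
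\item the limit of $H^5(Y_t,\QQ)$ is pure, and its Mumford--Tate group is the
full group of symplectic similitudes;
\item $X_t$ and $Y_t$ are derived equivalent;
\item $Y_t$ has Picard number one, and every CY manifold birational to $Y_t$ is
isomorphic to it.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{arith}
For every prime $p$ and every $n\geq4$ there are a finite extension $K/\QQ_p$
and CY $n$-folds $X$ and $Y$ over $K$ such that
\[
H^k(X_{\overline K},\ZZ_\ell)\cong H^k(Y_{\overline K},\ZZ_\ell)
\]
as Galois modules for all $k$ and all primes $\ell$, including $\ell=p$. The
variety $X$ has a smooth projective model over $\OO_K$, and $Y$ does not have
potentially good reduction.
\end{theorem}

\subsection{The Varieties $X_A$ and $Y_A$}

We specify $N$, a vector space $L$ with a nonzero vector $l_0$, a variety $B$,
a subbundle $\LL\subset L\otimes\OO_B$ of rank $N$, and a product of projective
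spaces $\Pi$ containing $\PP(\LL)$.

\textbf{Case $n=5$.} Take $N=9$ and $\dim L=9$. Let $B$ be a point, $\LL=L$ and
$\Pi=\PP(L)$.

\textbf{Case $n\neq5$.} Take $N=7$ and $d=n-3$, so that $d=1$ or $d\geq3$. Let
$L=L'\oplus\langle l_0,l_1\rangle$ with $\dim L'=6$. Let
\[
B=\{(\lambda,z):\lambda_0f(z)+\lambda_1g(z)=0\}\subset\PP^1\times\PP^d
\]
be a smooth hypersurface, where $f$ and $g$ have degree $d+1$. It is birational
to $\PP^d$. Put
\[
\LL_{(\lambda,z)}=L'\oplus\langle\lambda_0l_0+\lambda_1l_1\rangle,\qquad
\Pi=\PP(L)\times\PP^1\times\PP^d .
\]

In both cases $\det\LL\cong\omega_B$ and $\dim B+N-4=n$. An injective linear
map $A:L\to\wedge^2V^*$ embeds $\LL$ in $\wedge^2V^*\otimes\OO_B$. Let $X_A$
and $Y_A$ be the resulting varieties of Section 3. For a subspace
$L''\subset L$ let $Z_A(L'')\subset G$ be the linear section defined by
$A(L'')$. Let $F_A\subset\PP(L)$ be the preimage of $\Pf$. For $n=5$ we have
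$X_A=Z_A(L)$ and $Y_A=F_A$.

\begin{definition}
An injective map $A$ is \emph{admissible} if $X_A$, $Z_A(L)$ and, for $n\neq5$,
$Z_A(L')$ are transverse. It is \emph{regular} if it is admissible and
$\PP(A(L))\cap\Sigma=\emptyset$.
\end{definition}

Admissibility is an open condition. Let $\mathcal{B}$ be the closed set of all
linear maps $A$ such that $\dim\ker A(l)\geq5$ for some $l\neq0$. Since
$\Sigma$ has codimension $10$,
\begin{equation}\label{codim}
\operatorname{codim}\mathcal{B}\geq10-\dim\PP(L)\geq2 .
\end{equation}

\begin{proposition}\label{general}
Over an algebraically closed field of characteristic zero, let $A$ be regular.
Then $X_A$ and $Y_A$ are CY $n$-folds. Every ample line bundle on $Y_A$ has a
positive power which is the restriction of an ample line bundle on $\Pi$.
\end{proposition}

\textbf{Proof of Proposition \ref{general}:} We may work over $\CC$. By Lemma
\ref{dual} and (\ref{can}), both varieties are smooth of dimension $n$ with
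trivial canonical bundle. By Theorem \ref{coh} they have the same Hodge
numbers.

Let $n=5$. The Lefschetz theorem shows that $X_A$ is a CY fivefold with
$b_2=1$. So $b_2(Y_A)=1$. A smooth fivefold in $\PP^8$ is simply connected by
the Barth--Larsen theorem \cite{Lar}. This settles the case $n=5$.

Let $n\neq5$. Then $Z=Z_A(L')$ is a smooth Fano fourfold with $b_2=1$. Apply
Lemma \ref{dual} and (P3) to $A(L)$, regarded as a bundle over a point. They
show that $F_A\subset\PP^7$ is a smooth Fano fourfold too. The fibers of
$X_A\to B$ and $Y_A\to B$ are hyperplane sections of $Z$ and $F_A$
respectively. By the Lefschetz theorem all of them, including the singular
ones, are connected and simply connected. So any covering of $X_A$ or $Y_A$
descends to $B$. As $B$ is smooth and rational, $X_A$ and $Y_A$ are simply
connected.

The variety $X_A$ is an anticanonical divisor in $Z\times B$, and
$H^i(Z\times B,\OO)=0$ for $i>0$. By Serre duality $H^i(X_A,\OO)=0$ for
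$0<i<n$. Hence $X_A$ and $Y_A$ are CY $n$-folds.

The second cohomology of each fiber of $X_A\to B$ is generated by the
hyperplane class. The Leray spectral sequence gives
$b_2(Y_A)=b_2(X_A)=b_2(B)+1$. So every rational divisor class on $Y_A$ has the
form $a\xi+D$, with $D$ pulled back from $B$. Suppose that this class is ample.
Restriction to a fiber of $Y_A\to B$ gives $a>0$. Choose a point
$x\in F_A\cap\PP(L')$. Then $\{x\}\times B\subset Y_A$, and $\xi$ is trivial on
this subvariety. So $D$ is ample on $B$.

If $d=1$, then $B\cong\PP^1$ and $D$ is a positive multiple of $\OO(1,1)$. If
$d\geq3$, the Lefschetz theorem gives $D=\OO(b,c)$ with $b,c\in\QQ$. Both
projections of $B$ contract curves, so $b,c>0$. Proposition \ref{general} is
proved. $\blacksquare$

\begin{proposition}\label{special}
Over an algebraically closed field of any characteristic there are $B$ and an
admissible $A_0$ such that $Y_{A_0}$ is normal of pure dimension $n$, is
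singular, and has no ruled component.
\end{proposition}

\textbf{Proof of Proposition \ref{special}:} Fix a form $\alpha_0$ whose kernel
$W$ has dimension $5$. Let $A_0$ be general among the maps with
$A_0(l_0)=\alpha_0$. Put $c=\dim L-1$, so that $c$ is $7$ or $8$.

\emph{Step 1: admissibility.} By (P1) the singular locus of $H_{\alpha_0}$ is
$\Gr(2,W)$, which has dimension $6$. The intersection of $c\geq7$ general
hyperplanes misses it. So $Z_{A_0}(L)$ is transverse by Bertini's theorem.
This is all that is needed for $n=5$.

For $n\neq5$, the sections $Z_{A_0}(L')$ and
$Z_{A_0}(L'\oplus\langle l_1\rangle)$ are general, hence transverse. Let
$\widetilde Z\to\PP^1$ be the total space of the pencil on $Z_{A_0}(L')$
spanned by $\alpha_0$ and $A_0(l_1)$. It is the blow-up along $Z_{A_0}(L)$, so
it is smooth, and it has a smooth fiber. For general $f$ and $g$, the variety
$B$ is smooth and $B\to\PP^1$ has a smooth fiber. Thus both maps have finitely
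many critical values. After a general linear change of the pair $(f,g)$ the two
sets of critical values are disjoint, and $B\to\PP^1$ is smooth over $(1:0)$.
Then $X_{A_0}=\widetilde Z\times_{\PP^1}B$ is smooth of dimension $n$.

\emph{Step 2: $\PP(A_0(L))$ meets $\Sigma$ only at $\alpha_0$.} The projection
of $\Sigma$ from $\alpha_0$ has codimension at least $9$. The projection of
$\PP(A_0(L))$ is a general linear space of dimension $c-1\leq7$. So they are
disjoint.

\emph{Step 3: the singularity of $F=F_{A_0}$ at $l_0$.} By (P2), $F$ is locally
the preimage of the cone over $\Gr(2,5)$ under a map $\sigma$ from $\PP(L)$ to
$\wedge^2W^*$. The differential of $\sigma$ at $l_0$ is injective, and its image
is a general subspace $\Lambda$ of dimension $c$. The equations of the cone are
quadrics. So the tangent space of $F$ at $l_0$ has dimension $c$.

Blow up $l_0$ in $\PP(L)$, with exceptional divisor $E=\PP(\Lambda)$. Near $E$
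the map $\sigma$ defines a morphism to $\PP^9$, under which $\OO(1)$ pulls back
to $\OO(-E)$. Its restriction to $E$ is transverse to $\Gr(2,5)$ by Bertini's
theorem. Hence the preimage of $\Gr(2,5)$ is smooth of codimension $3$ near
$E$, and it is the strict transform $\widetilde F$ of $F$. In particular $F$
has dimension $c-3$ at $l_0$ and is singular there.

The normal bundle of $\Gr(2,5)$ has determinant $\OO(5)$. By adjunction, the
discrepancy of $E\cap\widetilde F$ over $F$ is
\begin{equation}\label{disc}
(c-1)-5=c-6>0 .
\end{equation}

\emph{Step 4: conclusion.} Over a neighborhood of $l_0$ the map $Y_{A_0}\to F$
is smooth and surjective. Indeed, it is the identity for $n=5$, and otherwise
it is a base change of $B\to\PP^1$ near $(1:0)$. Outside the fiber over $l_0$,
the scheme $Y_{A_0}$ is smooth of dimension $n$ by Step 2 and Lemma \ref{dual}.
So it has pure dimension $n$, and its singular locus is nonempty of
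codimension $c-3\geq4$. By (P3) and (\ref{can}) it is Gorenstein with trivial
dualizing sheaf. In particular it is normal.

Pulling back $\widetilde F\to F$ gives a resolution of $Y_{A_0}$. By
(\ref{disc}) its canonical divisor is effective. A smooth projective variety
with a nonzero canonical form is not ruled, in any characteristic. Proposition
\ref{special} is proved. $\blacksquare$

\subsection{Proofs of Theorems \ref{main}, \ref{five} and \ref{arith}}

\textbf{Proof of Theorem \ref{main}:} Take $B$ and $A_0$ over $\CC$ as in
Proposition \ref{special}. Put $A_t=A_0+tA_1$ with $A_1$ general, and let
$X_t=X_{A_t}$ and $Y_t=Y_{A_t}$. For small $t$ the map $A_t$ is admissible,
which gives part 2. By (\ref{codim}) it is regular for small $t\neq0$. So the
fibers over $\Delta^*$ are CY $n$-folds by Proposition \ref{general}.

Variations of rational Hodge structure of weight $k$ form an abelian category
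whose objects have finite length. By the Krull--Schmidt theorem we may cancel
$C^k$ in Theorem \ref{coh}. This gives part 1.

Let $\YY\subset\Pi\times\Delta$ be the total space of the $Y_t$. All its fibers
have dimension $n$. By (P3) it is Cohen--Macaulay of pure dimension $n+1$, and
so it is flat over $\Delta$. Proposition \ref{special} gives condition 1 of
Theorem \ref{crit}, and Proposition \ref{general} gives condition 2. Part 3
follows from Corollary \ref{fill}.

Finally, let $\mathcal{U}$ be a small ball of admissible maps around $A_0$. The
$Y_A$ form a smooth family of submanifolds of $\Pi$ over
$\mathcal{U}\setminus\mathcal{B}$. This set is simply connected by
(\ref{codim}). So the family over a small circle $|t|=\varepsilon$ extends to a
smooth family of symplectic manifolds over a disk, with locally constant
symplectic class. Moser's theorem trivializes it. Theorem \ref{main} is proved.
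$\blacksquare$

\medskip
\textbf{Proof of Theorem \ref{five}:} Choose $A_0$ very general subject to
$A_0(l_0)=\alpha_0$. As in Step 1 above, seven general hyperplanes cut out a
smooth sixfold in $H_{\alpha_0}$. It has $H^5=0$ by the Lefschetz theorem, and
$X_0$ is a very general hyperplane section of it. Thus $H^5(X_0,\QQ)$ consists
of vanishing cohomology, and the monodromy of these hyperplane sections is
Zariski dense in the symplectic group \cite[Section 5]{De1}. The Mumford--Tate
group of a very general fiber contains a subgroup of finite index in the
monodromy group \cite[7.5]{De2}. Since the limit of $H^5(Y_t,\QQ)$ is
$H^5(X_0,\QQ)$, part 2 follows.

Here $B$ is a point, so $C^k=0$ for odd $k$, and Theorem \ref{coh} gives
integral isomorphisms in odd degrees. For even $k$ it shows that $H^k(Y_t,\ZZ)$
is free and of Tate type, with the same rank as $H^k(X_t,\ZZ)$. Both local
systems are trivial on $\Delta^*$, so they are isomorphic.

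The isomorphism in degree $5$ is defined over the space of all regular $A$.
This is a dense Zariski open subset of the space of admissible $A$, so its
monodromy is Zariski dense in the symplectic group as well. The two invariant
intersection forms are therefore proportional. Both are unimodular and both
polarize the Hodge structure, so they are equal. This proves part 1.

Segal and Thomas \cite{ST} proved that for $N=\dim L=9$ and general $A$, the
bounded derived categories of coherent sheaves on $X_A$ and $Y_A$ are
equivalent. As $A_1$ is general, this gives part 3.

We saw that $b_2(Y_t)=1$. A birational map between CY manifolds is an
isomorphism in codimension one. In Picard number one it matches the ample
generators, and so it is an isomorphism. Theorem \ref{five} is proved.
$\blacksquare$

\medskip
\textbf{Proof of Theorem \ref{arith}:} Take $B$ and $A_0$ over
$\overline{\mathbb{F}}_p$ as in Proposition \ref{special}. They are defined
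over a finite field. Let $K/\QQ_p$ be the unramified extension with this residue
field, and lift the equation of $B$ to $\OO_K$. The lifts of $A_0$ to $\OO_K$
are Zariski dense in the space of linear maps over $K$. Choose a lift $A$ whose
generic fiber is not in $\mathcal{B}$. It is regular over $K$.

Let $X$ and $Y$ be the generic fibers of $X_A$ and $Y_A$. They are CY $n$-folds
by Proposition \ref{general}. The scheme $X_A$ is smooth over $\OO_K$, because
$X_{A_0}$ is transverse. As in the proof of Theorem \ref{main}, the scheme
$Y_A$ is flat and satisfies the hypotheses of Theorem \ref{crit}. So $Y$ does
not have potentially good reduction.

The Galois modules in Theorem \ref{coh} are finitely generated over
$\ZZ_\ell$. Their endomorphism rings are finite $\ZZ_\ell$-algebras, so the
Krull--Schmidt theorem holds for them and we may cancel $C^k$. Theorem
\ref{arith} is proved. $\blacksquare$

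\section{Comparisons}

\subsection{Relationship with Vanishing Cycles}

The singular fiber in Theorem \ref{five} has a single singular point, which is
terminal by (\ref{disc}). It is essential that this point is not a complete
intersection. At an isolated complete intersection singularity, the volume form
always has a nonzero period on some vanishing cycle. This is a consequence of
classical results and is probably known to experts.

\begin{proposition}\label{lci}
Let $\YY\to\Delta$ be a flat projective family whose fibers over $\Delta^*$ are
CY $n$-folds, $n\geq2$. Suppose that $Y_0$ has canonical singularities and
trivial dualizing sheaf. If $Y_0$ has an isolated singular point $y$ which is a
complete intersection, then the limit mixed Hodge structure on $H^n(Y_t,\QQ)$
is not simple.
\end{proposition}

\textbf{Proof of Proposition \ref{lci}:} Let $\Omega$ generate
$\omega_{\YY/\Delta}$. Near $y$ write $\YY=\{h=0\}\subset\CC^{n+j}\times\Delta$,
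where $h=(h_1,\dots,h_j)$. Put $\psi=(h,t)$. The Brieskorn module
$\omega_\psi/d\Omega^{n-1}_\psi$ at $y$ is free of finite rank over
$\OO_{\CC^{j+1},0}$, and its fiber at a nearby regular value is the $n$-th
cohomology of the Milnor fiber (\cite{Gr}, \cite[Chapter 8]{Lo}).

Extend $\Omega$ to a generator of $\omega_\psi$. Since $y$ is a critical point
of $\psi$, the image of $d\Omega_\psi^{n-1}$ lies in
$\mathfrak{m}_y\omega_\psi$. So the class of $\Omega$ is part of a basis of the
Brieskorn module. Hence the Milnor fiber in $Y_t$ contains a cycle $\gamma$ with
\[
\int_\gamma\Omega\neq0 .
\]
This cycle is nonzero in $H_n(Y_t,\QQ)$ and zero in $H_n(\YY,\QQ)$. Therefore
the image of $H^n(Y_0,\QQ)$ in the limit is a proper substructure. It is
nonzero: $Y_0$ is Du Bois, so specialization is an isomorphism on
$\operatorname{Gr}_F^0$ \cite[Section 1]{KLSV}. Proposition \ref{lci} is
proved. $\blacksquare$

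\medskip
In the example of \cite{CvS} the singularities are not isolated, but again the
limit is not simple: the special fiber is birational to a rigid CY threefold.
By contrast, Theorem \ref{five} shows that a CY manifold can acquire
unavoidable singularities at a point whose Hodge structure is generic.

\subsection{Remaining Questions}

Gorenstein terminal threefold singularities are isolated hypersurface
singularities. So Proposition \ref{lci} excludes a three dimensional example
with a singular terminal limit and a simple limit Hodge structure. We do not
know whether Theorem \ref{main} holds for $n=3$. Nor do we know whether the
families $(Y_t)$ can be filled by a non-K\"ahler manifold. Finally, our
isomorphisms are additive. We do not claim that $X_t$ and $Y_t$ have isomorphic
cohomology rings.

\end{document}
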